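# Reward Continuations and the Uncomputability of Three-Player Repeated Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equilibrium payoffs of a discounted repeated game, with pure strategies and public randomization, form a convex set. For two players this set is a polygon and can be computed exactly. We show that for three players it cannot be computed, even approximately. We read a repeated game as a recursive program with choices, probabilities, and rewards, and we analyze it by passing reward continuations, a notion from the selection-monad semantics of Abadi and Plotkin. An incentive constraint modifies the continuation, and with three players the continuation can serve as the memory of a counter machine.

We obtain three results, each for every rational discount factor. There is a fixed game whose set of rational equilibrium payoffs is $\Pi^0_1$-complete. A player's best equilibrium payoff cannot be approximated within any constant factor. Finally, there is a game in which a player can receive 1 in equilibrium, but almost nothing in any equilibrium whose play is computable. The lower bounds also hold for extensive-form correlated equilibria.

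## 1 Introduction

Repeated games describe agents who meet again and again, and who can therefore reward and punish one another. Abreu, Pearce, and Stacchetti [APS90] characterized the equilibrium payoffs of a discounted repeated game as the greatest fixed point of an operator on sets. Algorithms based on this characterization usually treat the setting that we consider here. Actions are observed, strategies are pure, and the players share a public source of randomness. The set $V$ of subgame-perfect equilibrium payoffs is then convex.

Iterating the operator produces polytopes that shrink to $V$, but does not say how far away $V$ is. Judd, Yeltekin, and Conklin [JYC03] complement outer approximations with inner ones, without a guarantee that the two meet. For two players, Abreu and Sannikov [AS14] proved that $V$ is a polygon with a bounded number of vertices, from which it follows that $V$ can be computed exactly. Abreu, Brooks, and Sannikov [ABS20] extended the theory to stochastic games, and showed that with more players there may be infinitely many extreme equilibrium payoffs. Set-valued iterations have also been developed for correlated equilibria [MG07, MI09].

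As far as we know, it has remained open whether, for three or more players, an algorithm can decide membership in $V$ or compute $V$ to a prescribed accuracy. The undecidability results of Ummels and Wojtczak [UW11] do not apply, as they concern games on graphs without discounting or public randomization.

In this paper we answer both questions negatively (Theorems 6.1 and 6.3). We also show that some equilibrium payoffs require uncomputable play (Theorem 6.5). The games have three players and no states or chance moves, and the discount factor may be any rational number in $(0,1)$.

We take the notion of a reward continuation from the work of Abadi and Plotkin [AP23] on programs with choices, probabilities, and rewards. Using the selection monad [EO10], they let each choice consult a *reward continuation*, a function that evaluates the possible results of the choice. They prove that these local decisions yield the global optimum. They also distinguish programs by designing continuations that single out one alternative. Both techniques have analogues in our analysis of the program of Figure 1.

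```
let rec play() =
  choose a lottery over the moves, and draw a move a from it;
  reward(t[a]);                            // one reward per player
  require(payoff of the rest >= theta[a]); // nobody gains by deviating
  discount by delta;
  play()
```
*Figure 1. A repeated game as a program.*

The thresholds in the `require` statement express incentives. For example, in a prisoner's dilemma the players cooperate today only if the future is worth enough to each of them. An informal account of how this program can compute may be helpful.

- A reward continuation is essentially a vector of weights, one per player. When the threshold of player $i$ binds, the rest of the program is optimized with a larger $i$th weight, as in the multiplier method of Marcet and Marimon [MM19]. With two players this overwrites the only ratio of weights. With three, the ratio of the other two weights survives. A real number can thus be carried from one period to the next, and a few periods suffice to multiply it by any given positive rational.

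- A threshold can also force a lottery, by lying strictly between what two moves offer. Both moves must then be optimal for the same continuation, so a lottery provides conjunction. A choice between moves provides disjunction. Multiplication, conjunction, and disjunction suffice to simulate a counter machine.

Sections 2 and 3 contain supporting theory. In Section 2 we turn any finite family of moves into a game. In Section 3 we show that local inequalities between continuations give global bounds on equilibria. In Section 4 we define a small language that can express counter machines. In Section 5 we compile this language to games and prove an adequacy theorem (Theorem 5.5). We derive our main results in Section 6.

We use a notion from [AP23], but not its theorems. Three other ingredients are borrowed. The coding of counters by prime powers is Minsky's [Min67]. The use of a section of a convex hull to form a weighted sum is the Cayley trick [HRS00]. Placing configurations on a parabola, so that convex combinations cannot imitate them, is a device that appears, for example, in Monniaux's work on polyhedral invariants [Mon19].

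## 2 Repeated games and moves

Throughout, we fix a rational discount factor $\delta\in(0,1)$. Vectors are compared coordinatewise. We write $\mathbf 1$ for $(1,1,1)$, $e_i$ for the unit vectors, and $\|\cdot\|$ for the supremum norm.

### 2.1 Equilibria

A *game* $G$ has a finite set of actions for each player, and a rational payoff vector $r(a)$ for each action profile $a$. It is played in periods $0,1,2,\dots$, and all past actions are observed. The payoff of a play $a^0a^1\cdots$ is $(1-\delta)\sum_k\delta^k r(a^k)$.

We write $V(G)$ for the set of expected payoffs of subgame-perfect equilibria in pure strategies, when each period begins with a public signal drawn uniformly from $[0,1]$.

We also consider a much more permissive notion. A *correlation device* sends a private signal to each player at the start of each period. The joint distribution of these signals may depend on everything that happened in earlier periods. We write $V^c(G)$ for the set of payoffs of Nash equilibria, possibly in mixed strategies, of all extensions of the repeated game by such devices. Thus $V(G)\subseteq V^c(G)$, and extensive-form correlated equilibrium payoffs belong to $V^c(G)$.

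For a nonempty compact set $W$, let $B(W)$ be the convex hull of the points $(1-\delta)r(a)+\delta w$ such that $w\in W$ and, for every $i$,
$$(1-\delta)r_i(a)+\delta w_i\;\ge\;(1-\delta)\max_{a_i'}r_i(a_i',a_{-i})+\delta\min_{w'\in W}w'_i .$$
Set $B(\emptyset)=\emptyset$. We need the following known results only for upper bounds.

**Fact 2.1** ([APS90, AS14]). *The set $V(G)$ is compact and convex, and is the largest compact set $W$ with $W\subseteq B(W)$. It equals $\bigcap_k B^k(W_0)$, where $W_0$ is the convex hull of the stage payoffs. If there are two players and $n$ action profiles, then $V(G)$ has at most $3n$ extreme points.*

### 2.2 Games built from moves

A *move* is a pair $(t,\theta)\in\mathbb Q^3\times\mathbb Q^3$ with $\theta\ge0$ and $t+\delta\theta\ge 0$. It is *enabled* at $w\in\mathbb R^3$ if $w\ge\theta$, and its *output* at $w$ is $t+\delta w$.

Let $\mathcal M$ be a finite family of moves that includes the *null move* $(0,0)$. Choose a rational $R\ge1$ such that $t+\delta\theta\le(1-\delta)R\,\mathbf 1$ for all its moves, and set
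$$L=10R^2/(1-\delta)^2 .$$
In the game $G(\mathcal M)$, each of three players either names a move or *abstains*, written $*$. Player $i$ receives:

- $t_i/(1-\delta)$, if all three players name the move $(t,\theta)$;
- $-L$, if $i$ names a move and the three actions are not all the same;
- $(t_i+\delta\theta_i)/(1-\delta)$, if $i$ abstains and both other players name $(t,\theta)$;
- $0$, if $i$ abstains in any other circumstances.

All payoffs are at most $R$, and abstaining always pays at least $0$. The profile $(*,*,*)$ is a Nash equilibrium of the stage game, with payoff $0$.

A profile in which all players name a move *plays* that move. By convention, $(*,*,*)$ plays the null move. All other profiles are *wasteful*; in each of them some player receives $-L$.

Our first lemma is an instance of self-generation [APS90].

**Lemma 2.2.** *Let $W\subseteq\mathbb R^3$ be bounded. Suppose that each point of $W$ is a finite convex combination of outputs $t+\delta w$, where $(t,\theta)\in\mathcal M$, $w\in W$, and $w\ge\theta$. Then $W\subseteq V(G(\mathcal M))$.*

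*Proof.* The players keep track of a promise in $W$. They use the public signal to draw one of the outputs $t+\delta w$ in its decomposition. They all name the corresponding move, and the promise becomes $w$. After any deviation, they all abstain forever.

As $W$ is bounded, the expected payoff is the initial promise. A player $i$ who deviates once obtains at most $t_i+\delta\theta_i\le t_i+\delta w_i$. Abstaining forever is an equilibrium. The one-shot deviation principle therefore gives subgame perfection. ∎

### 2.3 Stable laws

To bound all kinds of equilibria at once, we retain only one necessary condition on them.

A *law* $P$ is a probability distribution on plays of $G(\mathcal M)$, and $\mathrm{pay}(P)$ is its expected payoff. If a finite history $h$ has positive probability $P(h)$, then $P_h$ is the conditional law of the rest of the play.

We call $P$ *stable* if, for every such $h$, every player $i$, and every action $\alpha$,
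$$\sum_{a:\ a_i=\alpha,\ P_h(a)>0}P_h(a)\,\Big[(1-\delta)r_i(a)+\delta\,\mathrm{pay}_i(P_{ha})-(1-\delta)r_i(*,a_{-i})\Big]\;\ge\;0. \tag{2.1}$$
If $P$ is stable, so is each $P_h$. Let $U$ be the set of payoffs of stable laws. It is bounded.

**Lemma 2.3.** *The law of any Nash equilibrium, with any correlation device, is stable. Hence $V(G(\mathcal M))\subseteq V^c(G(\mathcal M))\subseteq U$.*

*Proof.* Player $i$ could follow the equilibrium until $h$ has occurred and her strategy has produced $\alpha$, and then abstain, in that period and forever after. This does not affect the other players' actions in that period, and it pays at least $0$ in later periods. If (2.1) failed, the deviation would be profitable. ∎

A *waste point* is a vector $y\le R\mathbf 1$ with some coordinate at most $-9R$.

**Lemma 2.4.** *Let $P$ be stable. For each first profile $a$ with $P(a)>0$, set $y_a=(1-\delta)r(a)+\delta\,\mathrm{pay}(P_a)$, so that $\mathrm{pay}(P)=\sum_aP(a)y_a$.*

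1. *If $a$ plays a move, then that move is enabled at $\mathrm{pay}(P_a)$, and $y_a$ is its output there.*
2. *If $a$ is wasteful, then $y_a$ is a waste point.*
3. *The first profile is wasteful with probability at most $(1-\delta)/R$.*

*Proof.* Summing (2.1) over $\alpha$, with $h$ empty, shows that every stable law has a nonnegative payoff. This gives part 1 for $(*,*,*)$.

Suppose that all players name $\alpha=(t,\theta)$ in $a$. In (2.1), the bracket for $a$ is $\delta(\mathrm{pay}_i(P_a)-\theta_i)$. The bracket for any other profile in the sum is at most $-(1-\delta)L+\delta R<0$. So $\mathrm{pay}_i(P_a)\ge\theta_i$, which proves part 1.

Always $y_a\le R\mathbf 1$. If $a$ is wasteful, some coordinate of $y_a$ is at most $R-(1-\delta)L\le-9R$. This proves part 2.

Let $p$ be the probability in part 3. Summing the coordinates of $\mathrm{pay}(P)\ge0$ gives $0\le3R-p(1-\delta)L$, and the bound follows. ∎

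## 3 Reward continuations

### 3.1 Selection with thresholds

In [AP23], a computation with results in $X$ is a function $(X\to\mathbb R)\to\mathrm T(X)$, for a suitable monad $\mathrm T$. Its argument is the reward continuation. A choice keeps the alternative that the continuation prefers. A probabilistic choice gives the same continuation to both branches. A subcomputation receives a continuation that accounts for the surrounding program.

For us, results are payoff vectors and continuations are affine functions $\varphi:\mathbb R^3\to\mathbb R$. If a move $(t,\theta)$ receives $\varphi$, the rest of the program would ordinarily receive $w\mapsto\varphi(t+\delta w)$. However, the payoff that this function selects may violate the threshold. Since only payoffs $w\ge\theta$ matter, we may pass any function that is at least as large on those payoffs. The typical modification is to add a positive multiple of $w_i-\theta_i$.

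Accordingly, we say that a family $\Phi$ of continuations is *closed* if the following conditions hold.

- Its members are uniformly bounded on $U$, and negative at all waste points.
- There is a $\mu<1$ such that, for every $\varphi\in\Phi$ and every move $\alpha=(t,\theta)$, we are given $\varphi^\alpha\in\Phi$ and $\nu\in(0,\mu]$ with
$$\varphi(t+\delta w)\;\le\;\nu\,\varphi^\alpha(w)\qquad(w\ge\theta). \tag{3.1}$$

We say that $\varphi$ *rejects* $\alpha$ if (3.1) is strict for all $w\ge\theta$.

### 3.2 From local to global optimality

The next proposition says that a closed family bounds every equilibrium, and that an equilibrium attaining a bound must make locally optimal choices.

**Proposition 3.1.** *Let $\Phi$ be closed and let $\varphi\in\Phi$.*

1. *We have $\varphi\le0$ on $U$.*
2. *Suppose that $P$ is stable, $\varphi(\mathrm{pay}(P))=0$, and $P(a)>0$. Then $a$ plays some move $\alpha$. At $w=\mathrm{pay}(P_a)$ this move is enabled, (3.1) is an equality, and $\varphi^\alpha(w)=0$. In particular, $\varphi$ does not reject $\alpha$.*

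*Proof.* Let $e$ be the supremum of $\psi(w)$ over $\psi\in\Phi$ and $w\in U$. It is finite. By Lemma 2.4, each point of $U$ is a convex combination of waste points and of outputs of moves enabled at points of $U$. So $e\le\mu\max(e,0)$, and hence $e\le0$.

For part 2, we now know that $\varphi(y_a)\le0$ whenever $P(a)>0$. These values average to $0$, so all of them are $0$. Thus no $y_a$ is a waste point, and $0=\varphi(y_a)\le\nu\varphi^\alpha(w)\le0$. ∎

## 4 A language of forks and stops

### 4.1 Syntax and semantics

Fix a rational $\lambda\in(0,1)$. A *program* has finitely many *states*, each with a finite, possibly empty, set of *clauses*. There are two kinds of clause:

- $\mathsf{stop}(z)$, where the *stop value* $z\ge0$ is rational;
- $\mathsf{fork}(m_0,q_0;\,m_1,q_1)$, where $q_0,q_1$ are states and $m_0,m_1\ge0$ are rationals with $\lambda m_0^2<1<\lambda m_1^2$.

Programs act on a single number $x\ge0$. A stop tests whether $x=z$. A fork continues both at $q_0$ with $m_0x$ and at $q_1$ with $m_1x$. A state chooses one of its clauses.

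Formally, a set $Y$ of pairs $(s,x)$, with $s$ a clause and $x\ge0$, is *self-supporting* if its numbers $x$ are bounded and, for every $(s,x)\in Y$:

- if $s=\mathsf{stop}(z)$, then $x=z$;
- if $s=\mathsf{fork}(m_0,q_0;m_1,q_1)$, then for each $j\in\{0,1\}$ there is a clause $s_j$ of $q_j$ with $(s_j,m_jx)\in Y$.

A clause $s$ is *live at* $x$ if $(s,x)$ belongs to a self-supporting set. A state is live at $x$ if one of its clauses is. We write $\bar z$ for the largest stop value, or $0$ if there is none.

**Lemma 4.1.** *If a clause is live at $x$, then $x\le\bar z$. Consequently the live pairs form a self-supporting set. Multiplying all stop values by $\zeta>0$ multiplies the numbers in all live pairs by $\zeta$.*

*Proof.* If $x>\bar z$, the clause must be a fork. Its second branch multiplies $x$ by more than $\lambda^{-1/2}>1$. Repeating this argument contradicts boundedness. The other claims follow directly. ∎

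### 4.2 Counter machines

We use machines with two counters and four kinds of instruction: increment; test for zero, and otherwise decrement; nondeterministic jump; and halt.

Choose distinct primes $p_1,p_2$ with $\lambda p_i^2>1$, and code counter values by
$$\langle n_1,n_2\rangle=p_1^{-n_1}p_2^{-n_2}.$$

We need some auxiliary states. The state $\top$ has the single clause $\mathsf{stop}(0)$. For $I\subseteq\{1,2\}$ and rational $z>0$, the state $K(I,z)$ has the clause $\mathsf{stop}(z)$ and, for each $i\in I$, the clause $\mathsf{fork}(0,\top;\,p_i,K(I,z))$. For $x>0$, boundedness forces a stop after finitely many forks. Therefore
$$K(I,z)\text{ is live at }x\iff x=z\prod_{i\in I}p_i^{-n_i}\text{ for some natural numbers }n_i. \tag{4.1}$$

Each machine state becomes a program state, with the following clauses.

| Instruction | Clauses |
|---|---|
| increment counter $i$, go to $q$ | $\mathsf{fork}(1/p_i,q;\ p_1,K(\{1,2\},p_1))$ |
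| if counter $i$ is $0$ go to $q$, else decrement it and go to $q'$ | $\mathsf{fork}(1,q;\ p_1,K(\{3-i\},p_1))$ and $\mathsf{fork}(1,K(\{1,2\},1/p_i);\ p_i,q')$ |
| go to $q$ or to $q'$ | $\mathsf{fork}(1,q;\ p_1,K(\{1,2\},p_1))$ and $\mathsf{fork}(1,q';\ p_1,K(\{1,2\},p_1))$ |
| halt | none |

All these forks satisfy the required inequalities. Each describes one transition of the machine. We call its branch to an auxiliary state the *guard*, and its other branch the *main branch*.

**Lemma 4.2.** *A machine state $q$ is live at $\langle n_1,n_2\rangle$ if and only if the machine has an infinite run from $(q,n_1,n_2)$. Moreover, if a clause of $q$ is live there, then the transition that it describes is possible.*

*Proof.* By (4.1) and unique factorization, a guard leads to a live state exactly when its transition is possible. The main branch then leads to the code of the next configuration. So a live configuration always has a live successor.

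Conversely, given an infinite run, pair each clause that it uses with the code of the current counters. Together with the live pairs of the auxiliary states, these pairs form a self-supporting set. ∎

## 5 Compiling programs to games

Choose a rational $\kappa\in(1,2)$ with $\delta\kappa^2<1$, and set
$$\mu=\delta\kappa^2,\qquad\lambda=\delta^4\kappa,\qquad\kappa'=(1+\kappa)/2 .$$
Fix a program for this $\lambda$, and an integer $N\ge1$ that is used in Section 6.

A *branch* is a pair $b=(s,j)$, where $s=\mathsf{fork}(m_0,q_0;m_1,q_1)$ and $j\in\{0,1\}$. We write $m_b=m_j$ and $q_b=q_j$. The inequalities in the definition of forks give unique rationals $\tau_0,\tau_1>0$, depending on $s$, such that
$$\tau_0+\tau_1=1,\qquad\lambda(\tau_0m_0^2+\tau_1m_1^2)=1. \tag{5.1}$$

A number $x$ will be represented by a point of the parabola
$$u(x)=(2x,\,-2x-x^2,\,0).$$
Weights of the form $(1+x',1,\sigma)$ single out the point $u(x')$, because
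$$(1+x',1,\sigma)\cdot u(x)=x'^2-(x'-x)^2. \tag{5.2}$$

### 5.1 Gates

A repeated game has no states, so we represent control by the direction of the weight vector. We introduce a *gate* $s$ for each clause $s$, and three gates $b_1,b_2,b_3$ for each branch $b$.

Choose distinct rationals $\sigma_s\in(1,\kappa')$ for the clauses, and distinct rationals $\rho_b\in(\kappa',\kappa)$ for the branches. Each gate $g$ has *weights* $\Gamma_g(x)$, a *scale* $h_g$, an *entry coordinate* $i(g)$, and, unless it is a stop, a *direction* $d_g$. They are given in the following table, where $m=m_b$ and $\rho=\rho_b$. The constants $k_s$ are chosen below.

| $g$ | $\Gamma_g(x)$ | $h_g$ | $i(g)$ | $d_g$ |
|---|---|---|---|---|
| stop $s$ | $(1+x,\ 1,\ \sigma_s)$ | $1$ | $3$ | |
| fork $s$ | $(1+x,\ 1,\ \sigma_s+k_sx^2)$ | $1$ | $3$ | $(0,-\sigma_s,1)$ |
| $b_1$ | $(1+x,\ 1,\ \rho-x)$ | $\delta^3\kappa m^2$ | $3$ | $(1,-1-\rho,1)$ |
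| $b_2$ | $(\kappa(1+mx),\ 1,\ \rho-x)$ | $\delta^2\kappa m^2$ | $1$ | $(1,-\kappa(1+m\rho),\kappa m)$ |
| $b_3$ | $(\kappa(1+mx),\ \kappa,\ \rho-x)$ | $\delta\kappa m^2$ | $2$ | $(1,-1-m\rho,\kappa m)$ |

Along $s,b_1,b_2,b_3$, each step changes only the weight at the entry coordinate of the new gate. One further change, in the third coordinate, turns $\Gamma_{b_3}(x)$ into $\kappa\Gamma_{s'}(mx)$ for any clause $s'$. For the branch gates, direct calculation gives
$$\Gamma_g(x)\cdot d_g=0\quad\text{for all }x,\qquad |(d_g)_{i(g)}|\ge1. \tag{5.3}$$

**Centers.** Let $\gamma_g=\Gamma_g(0)\in[1,\kappa]^3$. Let $(\xi_g,\xi'_g)$ be the first and third coordinates of $\gamma_g$, each divided by the second. These pairs have the forms $(1,\sigma_s)$, $(1,\rho_b)$, $(\kappa,\rho_b)$, and $(1,\rho_b/\kappa)$, so they are distinct. The *center* of $g$ is
$$c_g=\big(2\xi_g,\ \ 2N+12-\xi_g^2-\xi_g'^2,\ \ 2\xi'_g\big).$$
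Its first coordinate is in $[2,4)$, its second exceeds $2N+4$, and its third exceeds $3/2$. For $g'\ne g$ we have
$$\gamma_g\cdot(c_{g'}-c_g)=-(\gamma_g)_2\big((\xi_g-\xi_{g'})^2+(\xi'_g-\xi'_{g'})^2\big)<0 .$$
Setting $A^*=(N,1,1)$, we also have $0<\gamma_g\cdot A^*<2N+4<\gamma_g\cdot c_g$.

**Anchors.** Given a rational $\ell>0$, we assign *anchors* to the gates:

- a stop $s$ has the anchor $c_s$;
- a fork $s$ has the anchors $A_{(s,0)}=c_s-\tau_1\ell d_s$ and $A_{(s,1)}=c_s+\tau_0\ell d_s$;
- a branch gate $g$ has the anchors $c_g\pm\ell d_g$.

A point is *foreign to* $g$ if it is $0$, $A^*$, or an anchor of another gate. We fix $\ell$ so small that every anchor is within $1/4$ of its center, and $\gamma_g\cdot(A-c_g)<0$ whenever $A$ is foreign to $g$.

For a fork $s$, set $k_s=\lambda(m_0^2-m_1^2)/\ell$. Then $\Gamma_s(x)\cdot\ell d_s=\lambda(m_0^2-m_1^2)x^2$. By (5.1), for either branch $b$ of $s$,
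$$\Gamma_s(x)\cdot(A_b-c_s)=(1-\lambda m_b^2)\,x^2. \tag{5.4}$$

**The range of $x$.** By continuity, we can fix a rational $\varepsilon\in(0,1/8]$ such that, for all $x\in[0,\varepsilon]$:

- **(E1)** $1+\varepsilon<\kappa$, and $1+m_b\varepsilon\le\kappa$ for all branches $b$;
- **(E2)** the third coordinate of $\Gamma_g(x)$ is in $(1,\kappa')$ for clause gates, and in $(\kappa',\kappa)$ for branch gates;
- **(E3)** $\Gamma_g(x)\cdot(A-c_g)<-20\varepsilon$ whenever $A$ is foreign to $g$.

It follows that $\Gamma_g(x)\in[1,\kappa^2]^3$ for these $x$.

**Rescaling.** For a branch gate $g$, let $\pi_g$ be the projection along $d_g$ onto the plane where coordinate $i(g)$ vanishes:
$$\pi_g(v)=v-\frac{v_{i(g)}}{(d_g)_{i(g)}}\,d_g .$$
For each branch $b$, define
$$v_b^4(x)=u(x),\qquad v_b^k(x)=\delta\,\pi_{b_k}\big(v_b^{k+1}(x)\big)\quad(k=3,2,1).$$
These vectors tend to $0$ with $x$. Nothing so far depends on the stop values. We can therefore multiply all stop values by a rational $\zeta>0$ so small that:

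- **(Z)** for $x\in[0,\bar z]$, the vector $u(x)$ and all the $v_b^k(x)$ have norm at most $\min(\varepsilon,\ell)$.

From now on, stop values and liveness refer to the rescaled program. Note that $\bar z\le\varepsilon$.

### 5.2 Moves

We use two forms of move:
$$\mathsf{rest}(y)=\big((1-\delta)y,\ 0\big),\qquad \mathsf{call}(A,g')=\big(A-\delta c_{g'},\ \ c_{g'}-\varepsilon(\mathbf 1-e_{i(g')})\big).$$
Write $v=w-c_{g'}$. The output of a call at $w$ is $A+\delta v$. The call is enabled exactly when $v_{i(g')}\ge0$ and the other coordinates of $v$ are at least $-\varepsilon$.

The family $\mathcal M$ consists of the null move $\mathsf{rest}(0)$ and the following moves, each *owned* by a gate:

- a stop $s=\mathsf{stop}(z)$ owns $\mathsf{rest}(c_s+u(z))$;
- a fork $s$ owns $\mathsf{call}(A_b,b_1)$ for each of its two branches $b$;
- for each of its anchors $A$, the gate $b_1$ owns $\mathsf{call}(A,b_2)$;
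- for each of its anchors $A$, the gate $b_2$ owns $\mathsf{call}(A,b_3)$;
- for each of its anchors $A$, the gate $b_3$ owns $\mathsf{call}(A,s')$ for every clause $s'$ of $q_b$.

Optionally, for one clause $s_0$ and one rational $x_0\in[0,\bar z]$, we add the *bonus move*
$$\big(A^*-\delta c_{s_0},\ \ c_{s_0}+u(x_0)\big),$$
which no gate owns.

All centers and anchors are at least $\mathbf 1$, as is $A^*$, so these pairs satisfy the conditions for being moves. We choose $R$ large enough for all possible $x_0$, and write $G$ for $G(\mathcal M)$. The results of this section hold with or without the bonus move.

### 5.3 Passing continuations

For each gate $g$ and each $x\in[0,\varepsilon]$, define
$$\varphi_{g,x}(y)=\Gamma_g(x)\cdot(y-c_g)-h_gx^2 .$$

**Lemma 5.1.** *The $\varphi_{g,x}$ form a closed family, with the following properties.*

1. *The continuation $\varphi_{g,x}$ rejects every move that $g$ does not own.*
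2. *If $g=\mathsf{stop}(z)$ and $x\ne z$, it also rejects the move that $g$ owns.*
3. *If $g=b_3$ and $m_bx>\varepsilon$, it also rejects all the moves that $g$ owns.*
4. *For any other call $\alpha=\mathsf{call}(A,g')$ owned by $g$, we have $\varphi_{g,x}^\alpha=\varphi_{g',x'}$, where $x'=m_bx$ if $g=b_3$ and $x'=x$ otherwise. Equality in (3.1) implies $w_{i(g')}=(c_{g'})_{i(g')}$.*

*Proof.* Uniform boundedness is clear. At a waste point $y$, since the weights lie in $[1,4]$ and $c_g\ge0$, we have $\varphi_{g,x}(y)\le-9R+8R<0$. It remains to establish (3.1). We write $\varphi$ for $\varphi_{g,x}$ and consider four cases.

*(a) A move $\mathsf{rest}(y)$.* We have
$$\varphi\big((1-\delta)y+\delta w\big)=(1-\delta)\varphi(y)+\delta\varphi(w),$$
so we take $\varphi^\alpha=\varphi$ and $\nu=\delta$, and examine $\varphi(y)$. If $g$ does not own the move, then $y$ is within $\varepsilon$ of a point foreign to $g$. So (E3) gives $\varphi(y)<-20\varepsilon+12\varepsilon<0$. If $g=\mathsf{stop}(z)$ owns the move, then $\varphi(y)=-(x-z)^2$ by (5.2).

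*(b) A call not owned by $g$, or the bonus move.* The output has the form $A+\delta v$, where $A$ is foreign to $g$ and $v=w-c_{g'}$ for some gate $g'$. The threshold ensures that $v+\varepsilon\mathbf 1\ge0$. Since $0\le\Gamma_g(x)\le\kappa^2\gamma_{g'}$,
$$\Gamma_g(x)\cdot v\;\le\;\kappa^2\,\gamma_{g'}\cdot(v+\varepsilon\mathbf 1)\;\le\;\kappa^2\varphi_{g',0}(w)+3\kappa^3\varepsilon .$$
Now $3\delta\kappa^3<6$, so (E3) gives
$$\varphi(A+\delta v)<\mu\,\varphi_{g',0}(w)-14\varepsilon .$$
The move is rejected.

*(c) A call as in part 4.* Let $v=w-c_{g'}$ and $i=i(g')$. Set $f=\kappa$ if $g=b_3$, and $f=1$ otherwise. The table, (E1), and (E2) give
$$f\,\Gamma_{g'}(x')=\Gamma_g(x)+\beta e_i\quad\text{for some }\beta>0 .$$
We also have
$$\Gamma_g(x)\cdot(A-c_g)-h_gx^2=-\delta f\,h_{g'}x'^2 .$$
For a fork, this follows from (5.4) and $\lambda=\delta^4\kappa$. For a branch gate, it follows from (5.3) and the scales in the table. Combining the two identities, we obtain
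$$\varphi(A+\delta v)=\delta f\,\varphi_{g',x'}(w)-\delta\beta v_i .$$
As $v_i\ge0$ and $\delta f\le\mu$, this gives (3.1), with equality only if $v_i=0$.

*(d) A call from $b_3$ to a clause $s'$, where $X=m_bx>\varepsilon$.* Let $v=w-c_{s'}$ and $\vartheta=(1+X)/(1+\varepsilon)$. By (E1), $1<\vartheta\le\kappa$. By (E2),
$$\vartheta\kappa\,\Gamma_{s'}(\varepsilon)=\Gamma_{b_3}(x)+\kappa(\vartheta-1)e_2+\beta e_3\quad\text{for some }\beta>0 .$$
The threshold gives $v_2\ge-\varepsilon$ and $v_3\ge0$. Therefore
$$\Gamma_{b_3}(x)\cdot v\;\le\;\vartheta\kappa\big(\varphi_{s',\varepsilon}(w)+\varepsilon^2\big)+\kappa(\vartheta-1)\varepsilon\;=\;\vartheta\kappa\,\varphi_{s',\varepsilon}(w)+\kappa\varepsilon X .$$
Using (5.3) and $h_{b_3}x^2=\delta\kappa X^2$, we find
$$\varphi(A+\delta v)\;\le\;\delta\vartheta\kappa\,\varphi_{s',\varepsilon}(w)-\delta\kappa X(X-\varepsilon).$$
Since $\delta\vartheta\kappa\le\mu$, this gives (3.1), and the move is rejected. ∎

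### 5.4 Adequacy

We first show that optimal equilibria execute the program. For a clause $s$ and $x\in[0,\varepsilon]$, say that a stable law $P$ *selects* $(s,x)$ if
$$\varphi_{s,x}(\mathrm{pay}(P))=0\quad\text{and}\quad\mathrm{pay}_3(P)=(c_s)_3 .$$
For a branch $b$ of $s$, a *$b$-route to $s'$* is a history of four profiles that play, in order, the call from $s$ to $b_1$, a call from $b_1$ to $b_2$, a call from $b_2$ to $b_3$, and a call from $b_3$ to the clause $s'$ of $q_b$.

**Lemma 5.2.** *Suppose that $P$ selects $(s,x)$.*

1. *If $s=\mathsf{stop}(z)$, then $x=z$.*
2. *If $b$ is a branch of $s$, then some $b$-route has positive probability. For every $b$-route $h$ to $s'$ with $P(h)>0$, we have $m_bx\le\varepsilon$, and $P_h$ selects $(s',m_bx)$.*

*Consequently $s$ is live at $x$.*

*Proof.* We use Proposition 3.1(2) and Lemma 5.1 throughout. Part 1 holds because some move must escape rejection.

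For part 2, every first profile $a$ of positive probability plays $\mathsf{call}(A_b,b_1)$ for a branch $b$ of $s$. Moreover,
$$\varphi_{b_1,x}(\mathrm{pay}(P_a))=0\quad\text{and}\quad\mathrm{pay}_3(P_a)=(c_{b_1})_3 .$$
The output $y_a$ therefore has third coord $(A_b)_3$. These coordinates average to $(c_s)_3$, and
$$(A_{(s,0)})_3<(c_s)_3<(A_{(s,1)})_3 .$$
So both branches occur with positive probability.

Now apply the same two results to $\varphi_{b_1,x}$, then to $\varphi_{b_2,x}$, and then to $\varphi_{b_3,x}$. At each stage, every profile of positive probability plays a call owned by the current gate, and the next continuation vanishes at the conditional payoff. At the last stage the call is not rejected, so $m_bx\le\varepsilon$. Equality in (3.1) supplies the condition on the third coordinate.

Parts 1 and 2 show that the pairs selected by stable laws form a self-supporting set. ∎

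For the converse we need to know how the parabola is transformed along a route.

**Lemma 5.3.** *For every branch $b$ and every $x$, we have $\delta\,v_b^1(m_bx)=\lambda m_b^2\,u(x)$.*

*Proof.* Write $m$ for $m_b$ and $v^k$ for $v_b^k(mx)$. Let $x'$ be any real number, and write $\Gamma_k$ for $\Gamma_{b_k}(x')$.

By (5.3), $\Gamma_k\cdot v^k=\delta\,\Gamma_k\cdot v^{k+1}$ for $k=1,2,3$. For $k=1,2$, the vectors $\Gamma_k$ and $\Gamma_{k+1}$ differ only in coordinate $i(b_{k+1})$, where $v^{k+1}$ vanishes. Hence
$$\Gamma_1\cdot v^1=\delta^3\,\Gamma_3\cdot u(mx)=\delta^3\kappa m^2(2xx'-x^2)=\Gamma_1\cdot\big(\delta^3\kappa m^2u(x)\big).$$
Both $v^1$ and $u(x)$ have third coordinate $0$, and the first two coordinates of $\Gamma_1$ are $1+x'$ and $1$. As $x'$ is arbitrary, $v^1=\delta^3\kappa m^2u(x)$. ∎

**Lemma 5.4.** *If $s$ is live at $x$, then $c_s+u(x)\in V(G)$. If the bonus move is present and $s_0$ is live at $x_0$, then also $A^*+\delta u(x_0)\in V(G)$.*

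*Proof.* Let $W$ consist of:

- the points $c_s+u(x)$, for $s$ live at $x$;
- the points $c_{b_k}+v_b^k(x)$, for $k=1,2,3$ and $q_b$ live at $x$.

By Lemma 4.1 and (Z), all these displacements have norm at most $\min(\varepsilon,\ell)$. Each vanishes at the entry coordinate of its gate. So every call to a gate is enabled at the points of $W$ associated with that gate. We check the hypothesis of Lemma 2.2.

If $s$ is a stop, then $c_s+u(x)$ is the output of the move owned by $s$ at that same point.

Next consider $c_{b_k}+v_b^k(x)$. By the definition of $\pi_{b_k}$, it equals
$$c_{b_k}+\delta v_b^{k+1}(x)+\omega\,d_{b_k}$$
for some scalar $\omega$. By (5.3) and (Z), $|\omega|\le\ell$. The point is therefore a convex combination of the two points $c_{b_k}\pm\ell d_{b_k}+\delta v_b^{k+1}(x)$. These are outputs of calls owned by $b_k$. For $k<3$ they are outputs at $c_{b_{k+1}}+v_b^{k+1}(x)\in W$. For $k=3$ they are outputs at $c_{s'}+u(x)\in W$, where $s'$ is a clause of $q_b$ live at $x$.

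Finally, suppose that a fork $s$ is live at $x$. For each branch $b$ of $s$, the state $q_b$ is live at $m_bx$. So $c_{b_1}+v_b^1(m_bx)\in W$. By Lemma 5.3, the output of $\mathsf{call}(A_b,b_1)$ at this point is $A_b+\lambda m_b^2u(x)$. By (5.1),
$$\sum_{j=0,1}\tau_j\big(A_{(s,j)}+\lambda m_j^2u(x)\big)=c_s+u(x).$$

For the last claim, add $A^*+\delta u(x_0)$ to $W$. It is the output of the bonus move at $c_{s_0}+u(x_0)$. ∎

**Theorem 5.5** (Adequacy). *For every clause $s$ and every $x\in[0,\bar z]$, the following are equivalent:*

1. *$s$ is live at $x$;*
2. *$c_s+u(x)\in V(G)$;*
3. *some stable law has payoff at least $c_s+u(x)$.*

*Moreover, every law as in (3) selects $(s,x)$.*

*Proof.* Lemma 5.4 gives (1)⇒(2), and Lemma 2.3 gives (2)⇒(3).

Suppose that $P$ is stable and $\mathrm{pay}(P)\ge c_s+u(x)$. By (5.2), $\varphi_{s,x}(c_s+u(x))=0$. By Proposition 3.1(1), $\varphi_{s,x}(\mathrm{pay}(P))\le0$. All three weights are positive, so $\mathrm{pay}(P)=c_s+u(x)$. Thus $P$ selects $(s,x)$, and Lemma 5.2 gives (1). ∎

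## 6 Undecidability

There is a deterministic two-counter machine for which
$$D=\{n:\text{the run from }(q_0,n,0)\text{ is infinite}\}$$
is $\Pi^0_1$-complete under many-one reductions [Min67]. We may assume that its first instruction is an increment, by prefixing an increment and a matching decrement. The state $q_0$ then has a single clause $s_0$.

After rescaling, input $n$ is represented by $x^{(n)}=\zeta p_1^{-n}$. This lies in $[0,\bar z]$, since $\zeta p_1$ is a stop value. By Lemmas 4.1 and 4.2, $s_0$ is live at $x^{(n)}$ exactly when $n\in D$.

### 6.1 Membership

**Theorem 6.1.** *For every rational $\delta\in(0,1)$ there is a three-player game $G$ such that $V(G)\cap\mathbb Q^3$ is $\Pi^0_1$-complete. Every set of rational vectors between $V(G)\cap\mathbb Q^3$ and $V^c(G)\cap\mathbb Q^3$ is $\Pi^0_1$-hard. In contrast, for two players, membership of a rational vector in $V(G)$ is decidable, uniformly in $G$ and $\delta$.*

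*Proof.* Compile the machine without a bonus move. By Theorem 5.5 and Lemma 2.3, the rational point $c_{s_0}+u(x^{(n)})$ lies in $V(G)$ if $n\in D$, and lies outside $V^c(G)$ otherwise. This proves hardness.

The sets $B^k(W_0)$ of Fact 2.1 are rational polytopes, computable from $k$. So membership in their intersection is $\Pi^0_1$.

For two players and $n$ profiles, Fact 2.1 shows that $y\in V(G)$ exactly when there are $3n$ points whose convex hull $W$ contains $y$ and satisfies $W\subseteq B(W)$. This is a first-order statement about the real field, and so is decidable [Tar51]. ∎

### 6.2 Approximation

The bonus move turns the exact test of Theorem 5.5 into a large difference in payoffs.

**Lemma 6.2.** *Let $\mathcal C$ be a class of stable laws of the compiled game, closed under $P\mapsto P_h$. Suppose that the bonus move is not enabled at the payoff of any member of $\mathcal C$. Then $\mathrm{pay}_1(P)\le6$ for all $P\in\mathcal C$.*

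*Proof.* Let $S$ be the supremum of $\mathrm{pay}_1$ on $\mathcal C$; we may assume that $S>5$. We bound the first coordinates of the points $y_a$ of Lemma 2.4. The bonus move does not occur among them.

Suppose that $\mathsf{call}(A,g')$ is enabled at $w\in U$, and let $v=w-c_{g'}$. Then $v\ge-\varepsilon\mathbf 1$, and $\gamma_{g'}\cdot v\le0$ by Proposition 3.1(1). Hence $v_1\le4\varepsilon$. The output has first coordinate at most $4+\tfrac14+4\varepsilon\le5$.

Every move $\mathsf{rest}(y)$ in $\mathcal M$ has $y_1\le5$. So all the outputs that occur have first coordinate at most $5(1-\delta)+\delta S$. By Lemma 2.4(3), waste points contribute at most a further $1-\delta$. Thus $S\le6(1-\delta)+\delta S$, and $S\le6$. ∎

**Theorem 6.3.** *For all rational $\delta,\eta\in(0,1)$ there is a computable sequence of three-player games $G_n$, with fixed action sets and uniformly bounded payoffs, such that:*

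1. *if $n\in D$, some $y\in V(G_n)$ has $y_1\ge1$;*
2. *if $n\notin D$, every $y\in V^c(G_n)$ has $0\le y_1\le\eta$.*

*Proof.* Take $N\ge6/\eta$, and compile the machine with the bonus move for $s_0$ and $x_0=x^{(n)}$. Only the threshold of this move depends on $n$.

If $n\in D$, Lemma 5.4 gives a payoff in $V$ whose first coordinate is at least $N$. If $n\notin D$, Theorem 5.5 shows that the bonus move is enabled nowhere on $U$. Then Lemma 6.2 applies to the class of all stable laws, whose payoffs are nonnegative.

Dividing all stage payoffs by $N$ gives $G_n$. ∎

**Corollary 6.4.** *Fix a rational $\delta\in(0,1)$. No algorithm, given a three-player game $G$, computes a rational polytope within Hausdorff distance $1/3$ of $V(G)$. No algorithm approximates $\sup\{y_1:y\in V(G)\}$ within a constant factor, even on games whose equilibrium payoffs are all nonnegative. The same holds for every solution concept whose payoff sets lie between $V$ and $V^c$.*

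*Proof.* For sufficiently small $\eta$, such an algorithm would distinguish the two cases of Theorem 6.3. ∎

In particular, there is no computable bound on the number of iterations of $B$ needed to reach a given accuracy. Nor can an algorithm always produce inner approximations that converge to $V$, since comparing them with the outer ones would certify their accuracy.

### 6.3 Computable play

Call a law *computable* if the probability of each finite history can be computed, from that history, to any desired precision.

**Theorem 6.5.** *For all rational $\delta,\eta\in(0,1)$ there is a three-player game $G$ with the following properties.*

1. *Some $y\in V(G)$ has $y_1\ge1$.*
2. *Every Nash equilibrium whose law is computable pays player 1 at most $\eta$, whatever correlation device it uses.*

*Proof.* There is an infinite decidable binary tree with no computable infinite path [Kle52]. Take a nondeterministic two-counter machine that guesses successive bits, and halts when the guessed word leaves the tree. From $(q_0,0,0)$ it has an infinite run, but no computable one. As before, arrange that $q_0$ has a single clause $s_0$.

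Compile this machine with $N\ge6/\eta$ and the bonus move for $s_0$ and $x_0=\zeta$. By Lemmas 4.2 and 5.4, some payoff in $V$ has first coordinate at least $N$.

The computable stable laws are closed under $P\mapsto P_h$. We claim that none has a payoff at which the bonus move is enabled. Suppose that $P$ does. By Theorem 5.5, it selects $(s_0,x_0)$.

We now compute longer and longer histories $h$ of positive probability. We maintain that $P_h$ selects a pair $(s,x)$, where $s$ is a clause of a machine state and $x$ is the rescaled code of the current counters. By Lemmas 5.2 and 4.2, the transition described by $s$ is possible.

Let $b$ be the main branch of $s$. By Lemma 5.2, some $b$-route $h'$ has $P(hh')>0$. We can find one by approximating the finitely many candidate probabilities in parallel. By the same lemma, whichever route we find, $P_{hh'}$ selects a clause of the next machine state at the code of the next counter values.

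Continuing in this way, we compute an infinite run, which is a contradiction. So the claim holds, and Lemma 6.2 bounds player 1's payoff by $6$ in every computable stable law. It remains to apply Lemma 2.3 and divide all stage payoffs by $N$. ∎

Nachbar and Zame [NZ96] found computable strategies in repeated games that have no computable best response. In Theorem 6.5 the players may choose all their strategies together, and the payoff itself is out of reach of computable equilibrium play.

## 7 Conclusion

Reward continuations explain how local decisions can carry out a global optimization. In a repeated game, incentive constraints change the continuation as it is passed along, and with three players these changes can implement arbitrary computations. For pure strategies with public randomization, this places the boundary of decidability exactly between two and three players. The lower bounds extend to any larger number of players by adding players who have a single action.

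Our results concern exact equilibria, and our games have carefully chosen payoffs. They do not exclude algorithms for approximate equilibria, for which finite automata suffice [KS88]. It would be interesting to know whether $V$ can be approximated for generic payoffs. The constructed equilibria also make essential use of lotteries. So our results do not settle the corresponding problem for pure equilibria of discounted games without public randomization, which remains open for games on graphs [Bri26].
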